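\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,enumitem}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{infthm}{Theorem}
\renewcommand{\theinfthm}{\Alph{infthm}}
\def\EE{\mathbb{E}}
\def\SS{\mathcal{S}}
\def\out{\mathrm{out}}
\def\inn{\mathrm{in}}

\title{The Limits of Bidirectional Conductance Testing\\ in Directed Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Colliding random walks test whether a bounded-degree undirected graph has conductance $\phi$ in about $\sqrt n\cdot\mathrm{poly}(1/\phi)$ queries. Banerjee and Lofgren extended the underlying square-root speedup to non-reversible Markov chains, and proposed conductance testing in directed graphs as an application. We prove that no polynomial speedup of this form exists. For every $\alpha>0$, more than $n^{1-\alpha}$ queries are needed to distinguish a bounded-degree directed graph of conductance $1/\mathrm{polylog}(n)$ from one in which a constant fraction of the vertices cannot reach another constant fraction at all. This holds for adaptive algorithms that follow edges in both directions. We complement it with a tester that uses $n^{1/2+o(1)}$ queries when the conductance is at least $(\log n)^{-1/5}$. The complexity therefore moves from square-root to nearly linear within the polylogarithmic range, a transition that does not occur in undirected graphs. The lower bound extends to path finding in directed expanders, maximum flow and 2-SAT.
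\end{abstract}

\section{Introduction}

Many sublinear algorithms for Markov chains rest on the birthday paradox: two searches of size $\sqrt n$ can certify a connection that one search needs $n$ steps to find. In undirected graphs this gives estimators for transition probabilities, path-finding algorithms for expanders, and testers for conductance. Banerjee and Lofgren~\cite{BL} showed that, for typical targets, the first of these survives without reversibility. They suggested, without a formal statement, that conductance testing should extend to directed graphs as well. This paper determines when it does.

Let $G=(V,E)$ be a directed graph on $n$ vertices, with in- and out-degrees at most a constant $d$. Let $\out(S)$ and $\inn(S)$ count the edges leaving and entering $S\subset V$, and let $s(S)=\min\{|S|,n-|S|\}$. The \emph{conductance} is
\[
\Phi(S)=\frac{\out(S)}{d\cdot s(S)},\qquad \Phi(G)=\min_{\emptyset\ne S\subsetneq V}\Phi(S).
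\]
This is the usual cut notion of directed expansion~\cite{LTW}. For regular graphs it equals the conductance of the random walk. (Weighting cuts by the stationary distribution is unsuitable for testing in general, since $O(\log n)$ vertices can trap most of the stationary mass.)

We work in the \emph{bidirectional model}~\cite{BR}: a query names any vertex and returns its $j$th in-neighbor or its $j$th out-neighbor. A tester must accept if $\Phi(G)\ge\phi$, and reject if some cut with $s(S)\ge\epsilon n$ has much smaller conductance.

\subsection{Our Results}

Our main result rules out even the weakest version of this task, in which the sparse cut is balanced and has no outgoing edges.

\begin{infthm}[See Section~\ref{sec:analysis}]
For every $\alpha>0$ there is a $C$ such that $n^{1-\alpha}$ queries do not suffice to distinguish graphs with $\Phi(G)\ge(\log n)^{-C}$ from graphs having a set $S$ with $s(S)\ge n/3$ and $\out(S)=0$.
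\end{infthm}

Thus \emph{no tester makes $n^{1-\alpha}\,\mathrm{poly}(1/\phi)$ queries}, however large a gap we allow between the two conductances. The theorem follows from a statement about reachability: $n^{1-\alpha}$ queries cannot tell whether two marked sets of vertices are joined by $n/\mathrm{polylog}(n)$ vertex-disjoint paths or by no path.

Both statements would be trivial if a single hidden edge could separate the two cases. Here the cases differ in a $1/\mathrm{polylog}(n)$ fraction of the edges. Our second result shows that a polylogarithmic loss is unavoidable.

\begin{infthm}[See Section~\ref{sec:tester}]
For $\phi,\epsilon\ge(\log n)^{-1/5}$, there is a tester with $n^{1/2+o(1)}$ queries that accepts if $\Phi(G)\ge\phi$, and rejects if some $S$ with $s(S)\ge\epsilon n$ has $\Phi(S)\le\phi^3/(300\log\log n)$.
\end{infthm}

We do not determine the exact power of $\log n$ at which the transition occurs. Section~\ref{sec:apps} lists further consequences of the lower bound.

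\subsection{Existing Approaches for Conductance Testing}

The collision tester is due to Goldreich and Ron~\cite{GR}, and was analyzed in~\cite{CS,KS,NS}. In undirected graphs it separates conductance $\phi$ from being $\epsilon$-far from conductance $\Omega(\mu\phi^2)$, using $n^{1/2+\mu}\,\mathrm{poly}(\log n/(\phi\epsilon))$ queries. Chiplunkar et al.~\cite{CKKMP} showed that some loss in the exponent is necessary. For recent variants, also undirected, see~\cite{PS,Mel}.

For directed graphs, bidirectional estimation of PageRank values is now understood up to instance-optimality~\cite{BJTWY}. Such estimators do not decide conductance, because the paths that make a directed graph expand can have negligible probability under the random walk. To our knowledge, directed conductance had neither a sublinear tester nor a lower bound beyond those inherited from undirected graphs.

The closest work in technique is that of Behnezhad, Roghani and Rubinstein on matchings. They hide the levels of a layered graph behind a hierarchy of decoy vertices~\cite{BRR1}, and use recursion to handle algorithms that discover cycles~\cite{BRR2}. We borrow both ideas. Their instances have growing degree, and the optimum is large in both cases. For reachability no path may survive, so all decoy edges must respect one order, while degrees stay balanced. This calls for a different construction and analysis. Our backward evaluation of hidden variables is in the spirit of the lazy samplers of~\cite{AJ,FGWWY}. Our tester combines Eulerian reweighting~\cite{EMPS,LTW} with the local simulation method of Parnas and Ron~\cite{PR}.

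\section{The Lower Bound}

\subsection{Construction}

Fix $\alpha\in(0,1)$ and let $N\to\infty$. We use the constants
\[
k=\lceil1/\alpha\rceil,\qquad b=3k^2+3,\qquad K=2b^k+2,
\]
and the parameters
\[
R=\lceil\log_2N\rceil,\quad L=2R,\quad \kappa=L^{-k-4},\quad \gamma=\frac{\kappa}{2L},\quad \Gamma=\frac4\gamma,\quad D=8\Gamma^3 .
\]
Each of these, and its reciprocal, is at most polylogarithmic in $N$. Implicit constants may depend on $\alpha$.

\paragraph{Blueprints.}
A \emph{blueprint} $H$ has finitely many vertex \emph{classes} $c$, each with a mass $m_c>0$. The in-ports and the out-ports of a vertex form its two \emph{sides}. Each side of a class is divided into \emph{pools}, and a pool $P$ has $d_P$ ports per vertex. An \emph{edge type} $e$ joins an out-pool to an in-pool and has a mass $m_e>0$. For each pool $P$ of each class $c$ we require
\begin{equation}\label{eq:balance}
\sum_{e\text{ incident to }P}m_e=d_Pm_c .
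\end{equation}
To \emph{draw a type} at $P$ is to choose $e$ with probability $m_e/(d_Pm_c)$. Each class also has a public \emph{appearance}, which determines its numbers of in- and out-ports.

The random graph $G(H,N)$ has $n_c=\lceil Nm_c\rceil$ vertices of class $c$ and $\lfloor Nm_e\rfloor$ edges of type $e$. In each pool, the edge ends are assigned to ports by a uniformly random injection, and leftover ports stay vacant. The vertex names, and the port numbers on each side of each vertex, are uniformly shuffled.

\paragraph{The base.}
The blueprint $H_0$ has \emph{base classes} $(j,\sigma)$ of mass $1$, with \emph{position} $j\in\{0,\dots,K\}$ and \emph{sign} $\sigma\in\{+,-\}$. Edge types of mass $1$ join $(j,\sigma)$ to $(j+1,\sigma)$, through pools with one port. The appearance is $j$, together with $\sigma$ if $j\in\{0,K\}$.

\paragraph{The screen.}
Given a blueprint $H$, we define a blueprint $\SS(H)$ in which the edges of $H$ are hard to follow. It keeps the classes of $H$, now called \emph{inner}, with their masses, pools and appearances. It adds \emph{screen} vertices, each with a \emph{time} $i$ and a \emph{level} $a$ in $\{0,\dots,L\}$.

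We need probability distributions $(s_a(i))_a$ on levels, and a number $\eta$, such that $s_i(i)=\eta$ for all $i$ and the sums $C_a(i)=\sum_{a'\le a}s_{a'}(i)$ satisfy
\begin{equation}\label{eq:profile}
C_a(i+1)-C_a(i)=\kappa\,(1-C_a(i))\,C_a(i+1)-\frac{(1-\kappa)\eta}{D}\,\mathbf 1_{\{a=i\}}
\end{equation}
for $0\le a,i<L$. To find them, take $\eta\in[1/(2L),2/L]$ and $C_{-1}\equiv0$. For $a=0,\dots,L-1$ in turn, set $C_a(a)=C_{a-1}(a)+\eta$ and solve~\eqref{eq:profile} forward and backward in time. Each step changes a bounded value by $O(\kappa)$. So $C_a(i)=(a+1)\eta+O(\kappa L^2)$, and it is continuous in $\eta$. By the intermediate value theorem, some $\eta=(1+o(1))/L$ gives $1-C_{L-1}(L)=\eta$. With $C_L\equiv1$, every $s_a(i)$ is $(1+o(1))/L$, and hence at least $1/(2L)$.

The screen vertices with time $i$ and level $a$ have total mass $(s_a(i)/\eta)\sum_em_e$, where $e$ ranges over the edge types of $H$. Each has $D$ out-ports if $i<L$, and $D$ in-ports if $i>0$.
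\begin{itemize}[leftmargin=*]
\item If $a\ne i$, they form one class, with one pool per side.
\item If $a=i$, they are \emph{diagonal}. They form one class $(i,i,e)$ of mass $m_e$ for each edge type $e$ of $H$, called the \emph{label}. On each side with $D$ ports, one \emph{rail port} forms its own pool, and the rest form another.
\item The classes $(0,0,e)$ and $(L,L,e)$ are \emph{terminals}, and have one extra port. The type $e$ is replaced by two \emph{attachment} types of mass $m_e$. One runs from the tail pool of $e$ to the extra port of $(0,0,e)$. The other runs from the extra port of $(L,L,e)$ to the head pool of $e$.
\end{itemize}
The appearance of a screen vertex shows only its screen, its time, and whether it is a terminal.

All other edges run from a time $i$ to time $i+1$, and obey the following \emph{port rule}. A port of a vertex with time $i$ and level $a$ draws a variable $\beta$. With probability $1-\kappa$ it is blank. Otherwise it is a level drawn from $s(i+1)$ for an out-port, or from $s(i-1)$ for an in-port. The level of the neighbor is
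\[
\begin{array}{l|cc}
 &\text{out-port}&\text{in-port}\\\hline
\beta\text{ not blank}&\min\{a,\beta\}&\max\{a,\beta\}\\
\beta\text{ blank, rail port}&a+1&a-1\\
\beta\text{ blank, other port}&a&a
\end{array}
\]
Edges of the middle row are \emph{rail edges}. They join two rail ports with the same label. They are the only edges that raise the level, and the only edges with two diagonal endpoints. An edge type with a diagonal endpoint takes its mass from the rule at that endpoint. The others take it from either endpoint.

These masses are consistent. Normalize each time to have vertex mass $1$, and consider the edges from time $i$ to time $i+1$. Both columns give mass $D\kappa s_a(i)s_{a'}(i+1)$ to edges from level $a$ to level $a'<a$, and mass $(1-\kappa)\eta$ to rail edges. Equation~\eqref{eq:profile} says that they also agree on the level-preserving edges of levels at most $a$, for each $a$. So~\eqref{eq:balance} holds.

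Suppose we enter a diagonal vertex from a non-diagonal screen vertex. Then its label is distributed proportionally to $m_e$. Independently, we arrive at a rail port with a probability that depends only on the time, the direction, and whether the level changed.

\paragraph{The instances.}
Let $H_{j+1}=\SS(H_j)$. Both instances are $G(H_k,N)$, with the base class $(0,+)$ marked as \emph{sources}. The marked \emph{sinks} are $(K,+)$ in the YES instance and $(K,-)$ in the NO instance.

Every vertex has at most $2D$ ports. One screen multiplies the total mass of classes and edge types by $O(DL^2)$, and the least mass by at least $\gamma/2$. So the graph has $N(\log N)^{O(1)}$ vertices, and
\[
M:=N\cdot(\text{least mass of a class or edge type of }H_k)=N^{1-o(1)}.
\]

\subsection{Some Intuition Behind the Construction}

To follow an edge of $H$, an algorithm must pick the rail port $L$ times in a row. This would be easy if it could estimate levels. In a plain layered graph it could, by measuring how often random walks reach the terminals.

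The non-blank ports prevent this. Suppose the algorithm can recognize the $r$ lowest and the $r$ highest levels. All other vertices jump to these levels at exactly the same rates, so the jumps reveal nothing. Only the rare rail edges carry information about the next level, and that information is erased by jumps that the algorithm cannot yet recognize. Each additional level therefore multiplies the cost. Jumps only lower the level, so they create no new paths between inner vertices. The drift~\eqref{eq:profile} in the level sizes absorbs their flux and keeps the degrees balanced.

An algorithm with $q\gg\sqrt N$ queries also sees collisions, at rate about $q/N$, and these do reveal levels. We show that each collision helps with only polylogarithmically many crossings of the screen. Each screen thus reduces the number of useful queries by a factor of about $q/N=N^{-\alpha}$, and after $k$ screens none are left.

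\subsection{Analysis}\label{sec:analysis}

We first check that the two instances differ as intended.

\begin{lemma}\label{lem:gap}
The NO instance has no path from a source to a sink. The YES instance has $(1-o(1))N$ vertex-disjoint such paths.
\end{lemma}

\begin{proof}
A path between consecutive inner vertices of $\SS(H)$ climbs from level $0$ to level $L$ in $L$ steps. It therefore uses only rail edges and keeps its label, so it corresponds to an edge type of $H$. By induction, paths between base vertices preserve the sign.

For the YES instance, start with the $+$ path of $H_0$. At each screen, replace every edge type on it by the attachments and rail types with that label. The resulting sequence has $\ell=K(L+2)^k$ edge types. Its classes have mass at most $1$, its pools have one port per vertex, and its edge types have mass at least $(1-\kappa)^k$. Each edge type is thus a matching that misses at most $k\kappa N+1$ vertices of its tail class. At least $N-\ell(k\kappa N+1)=(1-o(1))N$ disjoint paths survive.
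\end{proof}

Next we study an idealized search without collisions. An \emph{explorer} on $H$ grows a rooted forest in a bounded number of steps. Each node has a hidden \emph{record}: its class, and the pool and edge type of each of its ports. There are three operations.
\begin{itemize}[leftmargin=*]
\item \textbf{Plant} a root, with a record chosen by the explorer.
\item \textbf{Open} an unused port. This creates a child, whose class and arrival pool are given by the edge type of that port. The child's ports are shuffled on each side. Its arrival port inherits the edge type, and its other ports draw types independently. The explorer sees only the child's appearance and the number of the arrival port.
\item \textbf{Inspect} a node, and see its record.
\end{itemize}
The explorer is \emph{$p$-blind} if each non-root node has probability at most $p$ of ever being inspected, conditioned on the whole history up to and including its creation, hidden records included. The following is our main lemma.

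\begin{lemma}\label{lem:screen}
Let $H$ have at most $2D$ ports per vertex. Every $p$-blind explorer $\mathcal E$ on $\SS(H)$ can be simulated by a $(10D^2Lp)$-blind explorer $\mathcal E'$ on $H$, with these properties.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item The nodes of $\mathcal E'$ are the inner nodes of $\mathcal E$. A node $v$ is a child of $u$ in $\mathcal E'$ exactly when, in $\mathcal E$, it descends from $u$ through diagonal nodes only.
\item If $Z$ and $Z'$ count the non-root nodes of $\mathcal E$ and $\mathcal E'$, then
\[
\EE[Z']\le\frac2\gamma\Big(\Gamma^{-R}+(L+11)p\Big)\EE[Z].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{strand} is a connected component of diagonal nodes in the forest. It is a path of at most $L+1$ nodes with a common label. It \emph{hangs from} an inner node $u$ if $u$ is the parent of its top node.

\medskip\noindent\textbf{The simulation.}
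The port rule does not depend on labels. So $\mathcal E'$ can generate all levels and rail ports with its own coins, and also the labels of strands that do not hang from an inner node. A strand hanging from $u$ is labeled by the edge type at a port of $u$, which $\mathcal E'$ need not know.

Suppose $\mathcal E$ opens the attachment port of a terminal. If that strand hangs from $u$, then $\mathcal E'$ opens the corresponding port of $u$. Otherwise $\mathcal E'$ knows the label, samples the new record itself, and plants a root. This gives (i).

To answer inspections, $\mathcal E'$ needs to inspect $u$ only if $\mathcal E$ inspects $u$, a node on a strand hanging from $u$, or a screen child of such a node. There are at most $1+2D(L+1)(1+2D)\le10D^2L$ of these nodes, and none is created before $u$. A union bound gives the blindness.

\medskip\noindent\textbf{Secret variables.}
For (ii), we answer the operations of $\mathcal E$ while reading as little randomness as possible. Give each non-root screen node, on each side with $D$ ports, a \emph{nominee}: a uniformly random port other than the arrival port. If the node is diagonal, its rail port on that side is the nominee, unless it is the arrival port.

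The \emph{secrets} are the nominees and the variables $\beta$ of non-root screen nodes. They are independent. All other randomness is public in this argument. This includes the draws that form the records of inner nodes. It also includes a spare label and a coin for each screen port, which determine the label and arrival pool if that port leads into a new strand.

The \emph{depth} of a screen node of level $a$ is $\min\{a,L-a\}\le R$. For a screen node $u$ of time $i$, let $h(u)=\min\{i,L-i\}$, which is its depth if it is diagonal. A screen node is \emph{free} if it is a root, or if its parent is a root or an inner node. The level and arrival pool of a free node are known when it is created.

We call a node \emph{resolved} once we have computed its level, so free nodes start out resolved. For any other screen node $v$, let $\beta_v$ be the variable of the parent's port that leads to $v$. Algorithm~\ref{alg:learn} reads the secrets. Each test in it reveals only its yes/no outcome.

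\begin{algorithm}[ht]
\caption{LEARN$(v,r)$}\label{alg:learn}
\begin{algorithmic}[1]
\STATE If $r<0$, or LEARN$(v,r)$ has been called before, return.
\STATE Call LEARN$(v,r-1)$. If $v$ is free, return. Let $u$ be the parent of $v$.
\STATE If $r=\max\{h(u)-1,0\}$, test whether the port leading to $v$ is a nominee of $u$. If it is, call LEARN$(\cdot,\min\{h(u)+1,R\})$ on $u$, and on the parent of $u$ if that is a screen node.
\STATE If $v$ is resolved, return.
\STATE Test whether $\beta_v=r$ (for an out-port of $u$) or $\beta_v=L-r$ (for an in-port). If so, resolve $v$ and return.
\STATE Call LEARN$(u,r)$. If $u$ has depth at most $r$, or if the test in line 3 just succeeded and $u$ is diagonal, read $\beta_v$ and resolve $v$.
\end{algorithmic}
\end{algorithm}

We claim that the resolutions in lines 5 and 6 need no further secrets, and that \emph{after LEARN$(v,r)$, the node $v$ is resolved or is known to have depth greater than $r$}. We use induction along the calls, which go only to ancestors or to smaller $r$.
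\begin{itemize}[leftmargin=*]
\item In line 5, either $r=0$, or LEARN$(v,r-1)$ reached line 6 and called LEARN$(u,r-1)$. So $u$ is resolved or has level in $[r,L-r]$. Either way the port rule gives the level of $v$.
\item To resolve $v$ in line 6, we must know whether its port is a rail port. This matters only if $u$ is diagonal. Then $h(u)\le r+1$, so the nominee test has been made. If it failed, the answer is no. If it succeeded, we also need the arrival pool of $u$. The call on the parent of $u$ tells us whether that parent is diagonal and whether it has the level of $u$. With the public coin, this determines the pool.
\item Suppose $v$ stays unresolved. Then $u$ has level strictly between $r$ and $L-r$. The tests in line 5 failed for $0,\dots,r$, so a non-blank $\beta_v$ keeps $v$ in this range. A rail edge leaves the range only if $u$ is diagonal with $h(u)=r+1$, and then line 6 would have resolved $v$.
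\end{itemize}

We also need a fact about strands.
\begin{quote}
$(*)$ If $v$ is diagonal and LEARN$(v,h(v))$ has been called, then the same holds for every ancestor of $v$ on its strand, and the top of the strand is known.
\end{quote}
Here a root ancestor is exempt from the call, and there is nothing to prove if $v$ is free. Otherwise let $u$ be the parent of $v$. Since $h(u)-1\le h(v)$, the nominee test for $v$ has been made. If it failed, $u$ is not on the strand. If it succeeded, LEARN$(u,h(u))$ has been called, so we know whether $u$ is diagonal. Induction gives $(*)$.

\medskip\noindent\textbf{Answering the explorer.}
When a non-root screen node $v$ is created, we call LEARN$(v,0)$. This determines its appearance. If $v$ is a terminal, then $(*)$ determines its label, and hence the record of any inner node opened from it.

When a non-root screen node $v$ is inspected, we call LEARN$(\cdot,R)$ on $v$ and on the screen nodes among its $L+2$ nearest ancestors. This determines the classes and arrival pools of $v$ and its parent. We then read the nominees of these two nodes and the variables $\beta$ at $v$. This gives the record of $v$, and resolves its present and future screen children.

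So the view of $\mathcal E$ is a function of the public randomness and of what has been read. Given this information, each secret has its prior law conditioned on the outcomes of its own tests and readings.

\medskip\noindent\textbf{Counting.}
An \emph{execution} is a call LEARN$(v,r)$ that passes line 1. Give every call the weight $\Gamma^r$, and let $\Psi<\infty$ be the expected total weight of executions. We bound $\Psi$ by the expected weight of all calls.
\begin{itemize}[leftmargin=*]
\item Calls from line 2 contribute at most $\Psi/\Gamma$.
\item At line 5, the variable $\beta_v$ is known only to differ from some other values. So the test succeeds with probability at least $\kappa/(2L)=\gamma$. Calls from line 6 contribute at most $(1-\gamma)\Psi$.
\item Consider the tests of one nominee made before any inspection reads it. They all have the same $r$. Each of the first $D/2$ succeeds with probability at most $2/D$. There is at most one later success, and it follows $D/2$ tests. So the expected number of successes is at most $4/D$ times the expected number of tests. A success makes two calls of weight at most $\Gamma^{r+2}$. These calls contribute at most $(8\Gamma^2/D)\Psi$.
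\item Node creations contribute at most $\EE[Z]$. An inspection makes at most $L+3$ calls. It also reads at most four nominees, whose later tests cause at most eight calls. In expectation at most $p\,\EE[Z]$ non-root nodes are inspected.
\end{itemize}
Since $1/\Gamma=8\Gamma^2/D=\gamma/4$, we obtain
\[
\Psi\le(1-\gamma/2)\Psi+\big(1+(L+11)p\,\Gamma^R\big)\EE[Z].
\]
Each non-root node of $\mathcal E'$ is reached through its own descending strand of $L+1$ nodes. By $(*)$, LEARN$(\cdot,R)$ was executed at the middle node of that strand. Hence $\Gamma^R\,\EE[Z']\le\Psi$, which proves (ii).
\end{proof}

We now return to finite graphs, where collisions take the role of inspections.

\begin{theorem}\label{thm:paths}
For every $\alpha>0$ there is a $C$ such that the following holds for infinitely many even $n$. There are two distributions on $n$-vertex directed graphs, with in- and out-degrees at most $2$ and with marked sources and sinks, such that:
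\begin{enumerate}[label=(\roman*),leftmargin=*]
\item YES graphs have $n/(\log n)^C$ vertex-disjoint source--sink paths;
\item NO graphs have no source--sink path;
\item any algorithm with $n^{1-\alpha}$ neighbor and mark queries distinguishes them with advantage $o(1)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Replace each vertex of $G(H_k,N)$ by a directed path on $2D$ vertices. The first $D$ take one in-port each, and the last $D$ take one out-port each. Put source marks on first vertices and sink marks on last vertices. Lemma~\ref{lem:gap} gives (i) and (ii).

A query to this graph can be answered with one query to $G(H_k,N)$, if the oracle also returns the arrival port and the marks. So it suffices to prove (iii) for a deterministic algorithm with $q=N^{1-\alpha+o(1)}$ such queries. Put $\theta=q/M=N^{-\alpha+o(1)}$. Since $k\alpha\ge1$,
\begin{equation}\label{eq:small}
q\,\big(\theta N^{o(1)}\big)^k=o(1).
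\end{equation}

\medskip\noindent\textbf{Step 1: Simulation by an explorer.}
The graph can be exposed by rejection sampling. To answer a query at an unexposed port, choose a uniformly random edge end or vacancy of its pool, repeating until it is unexposed. For an edge, then choose a uniformly random port of the pool at its other end, again repeating until it is unexposed. New vertices receive random unused names. If the algorithm names an unseen vertex, we use a separate step to choose a uniformly random vertex, repeating until it is unseen.

We make these choices using \emph{addresses}, which are independent and uniform in $[0,1)$. A vertex of class $c$ is chosen by dividing $[0,1)$ into $n_c$ equal intervals. An edge at a pool $P$ of class $c$ is chosen by drawing a type $e$ and an address $x$. The $j$th edge of type $e$ is selected if
\[
x\in[(j-1)\lambda,\,j\lambda),\qquad\text{where}\quad \lambda=\frac{m_c}{m_en_c}\in\Big[\frac{1-1/M}{Nm_e},\ \frac1{Nm_e}\Big].
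\]
Each edge then has the correct probability $1/(d_Pn_c)$. The leftover addresses, which select vacancies, are at least $1-2/M$. Two addresses that select the same vertex, or the same edge from either end, differ by at most $2/M$. A \emph{hit} is a pair consisting of a new address and a stored address within distance $2/M$. Hits can be detected without knowing any class or type.

The explorer keeps a node for each seen vertex. It stores the address of each seen vertex, \emph{owned} by that node, and the address of each exposed edge, owned by its two endpoints. It answers a query at a node $u$ by opening the port, which creates a child $w$, and then drawing an edge address and a vertex address.
\begin{itemize}[leftmargin=*]
\item If there is no hit, the edge and the vertex are new, and $w$ represents the vertex.
\item If there is a hit, the explorer inspects $u$, $w$ and the owners of the addresses hit. It completes the rejection sampling with its own coins, inspecting the owners at every further hit. Whenever it redraws the edge type, it plants a root for the far end, with a record sampled as for a child. The last node created represents the neighbor if that neighbor is new. Unused nodes are never extended.
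\end{itemize}
An unseen name is handled in the same way, with a root planted for each draw. The nodes inspected or created in a step with a hit are \emph{involved} in it. The edge types stored at unopened ports never influence an answer, so the simulation is exact.

We abort if an edge address is at least $1-2/M$, or if one step has more than $k^2$ hits. There are then $O(q)$ draws, and each has a hit with conditional probability $O(\theta)$. The first kind of abort has probability $O(\theta)$. The second requires $k+1$ draws with hits in one step, or $k+2$ addresses in an interval of length $4/M$. Both have probability $O(q\theta^{k+1})=o(1)$.

A step involves at most $b$ nodes. A node plays the role of $u$ or $w$ in at most $2D+1$ steps, and owns at most $2D+1$ addresses. So, conditioned on any history, the probability that future draws cause a given node to be involved in a step is at most
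\[
p=O(D\theta).
\]
In particular, the explorer is $p$-blind.

\medskip\noindent\textbf{Step 2: The forest does not follow the base.}
Call the classes of $H_0$ \emph{signed}. An edge type is signed if one of its endpoints is. In $\SS(H)$, the signed classes are the signed inner classes and the diagonal classes with a signed label. Each inherits a sign. The following hold for every $H_j$, by induction on $j$.
\begin{itemize}[leftmargin=*]
\item Adjacent signed classes have the same sign. Reversing all signs is a mass-preserving symmetry that fixes the unsigned classes.
\item In the undirected graph of signed classes, with signs ignored, each base position separates the smaller base positions from the larger ones.
\item A tree of signed nodes has at most $(K+1)(1+2D(L+1))^j$ nodes.
\end{itemize}
For the last two, note that signed screen nodes lie on strands, and a strand can join two inner nodes only along an edge type of the previous blueprint.

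A \emph{cluster} is a connected component of signed nodes in the forest, or a single unsigned node. Clusters have $N^{o(1)}$ nodes.

Apply Lemma~\ref{lem:screen} $k$ times. Since $\Gamma^{-R}\le1/N$, each application multiplies the bound on the expected number of non-root nodes by $\theta N^{o(1)}$. By~\eqref{eq:small}, with probability $1-o(1)$ the resulting explorer on $H_0$ has only roots. By Lemma~\ref{lem:screen}(i), no base node then descends from another within a cluster.

A path in a rooted tree is a union of two descending paths, so a path within a cluster contains at most two base nodes. By the separation property, \emph{every cluster contains at most two base positions}.

\medskip\noindent\textbf{Step 3: Hits connect few clusters.}
Each cluster starts as a \emph{group} of generation $0$. A step with a hit merges the groups of all nodes involved. The generation of the new group is one more than the largest generation merged. So a group of generation $g$ has at most $b^g$ clusters.

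For $g\le k$, these clusters never contain more than $N^{o(1)}$ nodes in total. Once the group is formed, it therefore takes part in another merge with probability at most $pN^{o(1)}$. There are $O(q)$ groups of generation $1$, and each group of generation $g+1$ consumes one of generation $g$. By~\eqref{eq:small}, with probability $1-o(1)$ no group reaches generation $k+1$.

Each group then contains at most $2b^k=K-2$ base positions. Call a run \emph{good} if it does not abort and every group misses some base position in $\{1,\dots,K-1\}$. We have shown that a run on the YES instance is good with probability $1-o(1)$.

\medskip\noindent\textbf{Step 4: Reversing signs.}
Describe a run by its random choices, omitting the types at unopened ports. In each group of a good run, take the least missing position $j\in\{1,\dots,K-1\}$. Reverse the sign of every signed node of the group whose class remains connected to position $K$ when position $j$ is deleted. Reverse the signs of the drawn edge types accordingly. Keep all addresses, shuffles and names.

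This is well defined. If both ends of a drawn edge type are signed, they lie in one group and on the same side of $j$. By symmetry, every random choice keeps its conditional probability.

The rejection sampling compares classes and edge types only within a group. Two that agree up to sign are reversed together, and two that differ otherwise remain different. So every comparison keeps its outcome.

Finally, no node at position $0$ is reversed, and every node at position $K$ is. The new run therefore gives, under the NO marks, exactly the answers that the old run gave under the YES marks. The map preserves groups and base positions, so it is injective. It matches all but $o(1)$ of the probability of YES runs to NO runs with the same transcript. This proves (iii).
\end{proof}

\begin{theorem}\label{thm:cond}
For every $\alpha>0$ there is a $C$ such that, for $d=4$ and infinitely many $n$, no algorithm with $n^{1-\alpha}$ queries distinguishes with probability $2/3$ between graphs with $\Phi(G)\ge(\log n)^{-C}$ and graphs having a set $S$ with $s(S)\ge n/3$ and $\out(S)=0$.
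\end{theorem}

\begin{proof}
Take a graph from Theorem~\ref{thm:paths}, with $\alpha/2$ in place of $\alpha$, on a set $U$ of $m$ vertices. Add two copies $U'$ and $U''$ of $U$, so that $n=3m$. On each copy put a fixed $3$-regular expander, with its edges directed both ways. Add the edges $v''\to v\to v'$ for all $v\in U$. Add $v'\to v$ for each source $v$, and $v\to v''$ for each sink $v$. A query to the new graph costs $O(1)$ queries to the old one.

In the NO case, the set reachable from $U'$ contains $U'$, avoids $U''$, and has no outgoing edge.

In the YES case, let $\rho m$ be the number of disjoint source--sink paths. Take any $S$ and let $x=\out(S)$. By expansion, each of $U'$ and $U''$ lies on one side of the cut, up to $O(x)$ vertices. The added edges give
\[
|S\cap U''|\le|S\cap U|+x,\qquad |S\cap U|\le|S\cap U'|+x .
\]
If $|S\cap U'|=O(x)$, then $|S|=O(x)$. If $|U''\setminus S|=O(x)$, then $n-|S|=O(x)$. Otherwise, all but $O(x)$ of the $\rho m$ disjoint paths from $U'$ to $U''$ start in $S$ and end outside it, so $x=\Omega(\rho m)$. In every case $\Phi(S)=\Omega(\rho)$.
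\end{proof}

\section{A Tester for Larger Conductance}\label{sec:tester}

\subsection{Algorithm}

The tester first checks that the edges can be given weights in $[\phi,1]$ that nearly balance every vertex. If so, a large cut that is sparse in one direction is sparse in both, and undirected walks will detect it.

For edge weights $w$, let $(Bw)_v$ be the weight entering $v$ minus the weight leaving $v$. Let $P$ be the lazy symmetric chain that crosses each incident edge, in either direction, with probability $1/(4d)$.

\begin{algorithm}[ht]
\caption{Directed-Conductance$(\phi,\epsilon,\mu)$}\label{alg:test}
\begin{algorithmic}[1]
\STATE Set $\psi=\mu\phi^3/300$, $T=\lceil6/(\epsilon\psi)\rceil$, $\ell=\lceil32\phi^{-2}\ln n\rceil$ and $\zeta=n^{-\mu/3}$.
\STATE Define $w$ by $T$ steps of accelerated projected gradient descent on $\frac12\|Bw\|_2^2$ over $[\phi,1]^E$, starting from the all-ones vector.
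\STATE Estimate $\|Bw\|_1/n$ within $d/T$, by evaluating $Bw$ at $O(T^2)$ random vertices. Reject if the estimate exceeds $5d/T$.
\STATE For $O(1/(\epsilon\zeta))$ random vertices $v$, test whether $P^\ell(v,\cdot)$ is uniform or at total variation distance at least $\zeta/4$ from uniform. Accept if all tests report uniform.
\end{algorithmic}
\end{algorithm}

\subsection{Performance Analysis}

\begin{theorem}\label{thm:test}
Let $\phi,\epsilon,\mu\in(0,1)$. There is a tester with
\[
\widetilde O\big(n^{1/2+\mu}/(\epsilon\phi^2)\big)+\exp\big(O(1/(\epsilon\mu\phi^3))\big)
\]
queries that, with probability $2/3$, accepts if $\Phi(G)\ge\phi$ and rejects if some $S$ with $s(S)\ge\epsilon n$ has $\Phi(S)\le\psi=\mu\phi^3/300$.
\end{theorem}

\begin{proof}
If the bound exceeds $dn$, read the whole graph. Otherwise run Algorithm~\ref{alg:test}. A value $(Bw)_v$ depends only on the ball of radius $O(T)$ around $v$, so it costs $(2d)^{O(T)}$ queries. Uniformity can be tested at distance $\zeta/4$ with $O(\sqrt n/\zeta^2)$ samples~\cite{DGPP}, and we repeat each test logarithmically often. This gives the query bound.

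\medskip\noindent\textbf{Acceptance.}
Let $\Phi(G)\ge\phi$. Then $\phi\cdot\inn(S)\le\out(S)$ for all $S$. By Hoffman's circulation theorem, this is the condition for some $w^*\in[\phi,1]^E$ to satisfy $Bw^*=0$.

For a convex objective with $\Lambda$-Lipschitz gradient, the accelerated method has error at most $2\Lambda\|w_0-w^*\|_2^2/T^2$ after $T$ steps~\cite{BT}. We use $\Lambda=4d$ and $\|w_0-w^*\|_2^2\le dn$. Hence $\|Bw\|_1/n\le4d/T$, and line 3 passes.

The chain $P$ has conductance at least $\phi/2$, so by Cheeger's inequality its spectral gap is at least $\phi^2/8$. Every $P^\ell(v,\cdot)$ is then within $n^{-3}$ of uniform. Line 4 draws $O(n)$ samples, so it passes too.

\medskip\noindent\textbf{Rejection.}
Let $S$ be a cut as in the statement. If $\|Bw\|_1>6dn/T$, line 3 rejects. Otherwise, summing $Bw$ over $S$ gives
\[
\phi\cdot\inn(S)\le\out(S)+6dn/T\le2\psi d\,s(S).
\]
Let $A$ be the smaller side of the cut and $f=\mathbf 1_A-|A|/n$. Then $\|f\|_2^2\ge|A|/2$ and $\langle f,(I-P)f\rangle\le3\psi|A|/(4\phi)$. Since $P$ is positive semidefinite, Jensen's inequality gives
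\[
\sum_{v\in A}(P^\ell f)(v)=\langle f,P^\ell f\rangle\ge\|f\|_2^2\Big(1-\frac{3\psi}{2\phi}\Big)^{\ell}\ge\frac{\zeta|A|}2 .
\]
As $P^\ell f\le1$, at least $\zeta\epsilon n/4$ vertices have $(P^\ell f)(v)\ge\zeta/4$. Their walks are $\zeta/4$-far from uniform, and line 4 samples one of them with high constant probability.
\end{proof}

Taking $\mu=1/\log\log n$ gives Theorem B. The next lemma shows that the tester also rejects every graph that is far, in edit distance, from having conductance $\Omega(\psi/d)$.

\begin{lemma}
Let $\epsilon\le1/6$, and suppose every $S$ with $s(S)\ge\epsilon n$ has $\Phi(S)>\psi$. Then changing $O(\epsilon dn)$ edges gives a graph with the same degree bound and conductance $\Omega(\psi/d)$.
\end{lemma}

\begin{proof}
Start with $Y=V$. While some $A\subset Y$ with $|A|\le|Y|/2$ has fewer than $\psi d|A|/2$ edges to $Y\setminus A$, or fewer than that many from it, move $A$ into $X^+$ or $X^-$ respectively. Let $X=X^+\cup X^-$. Every edge leaving $X^+$ or entering $X^-$ was counted at some removal. So $\out(X^+)$ and $\inn(X^-)$ are at most $\psi d|X|/2$.

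If $|X|$ ever reaches $2\epsilon n$, then at the first such time $|X|\le2n/3$. The larger of $X^+$ and $X^-$ then defines a cut that contradicts the hypothesis. So the process ends with $|X|<2\epsilon n$, and $Y$ induces a strongly connected graph.

Delete all edges at $X$, and use each vertex of $X$ to subdivide a different edge within $Y$. In the new graph, take $S$ with $|S\cap Y|\le|Y|/2$. Then $\out(S)\ge\psi d|S\cap Y|/2$. Each vertex of $S\cap X$ points into $S\cap Y$ or out of $S$. Hence $|S|\le(d+1)|S\cap Y|+\out(S)=O(\out(S)/\psi)$. For the other sets $S$, apply this argument to the complement with all edges reversed.
\end{proof}

\section{Applications of the Lower Bound}\label{sec:apps}

Each statement below holds for every fixed $\alpha>0$, on bounded-degree inputs.

\begin{itemize}[leftmargin=*]
\item\textbf{Bidirectional Search in Expanders:} In an undirected graph of conductance $\phi$, colliding walks connect any two vertices with $\widetilde O(\sqrt n/\phi^2)$ queries. In a directed graph, no algorithm with $n^{1-\alpha}\,\mathrm{poly}(1/\phi)$ queries exposes a path between two uniformly random vertices with probability $0.95$. Indeed, in the NO graphs of Theorem~\ref{thm:cond} a ninth of all pairs have no path, so a constant number of trials would distinguish the two cases. Averaging over targets, which gives the speedup in~\cite{BL}, does not help here.

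\item\textbf{Maximum Flow:} By Theorem~\ref{thm:paths}, $n^{1-\alpha}\,\mathrm{poly}(1/\epsilon)$ queries cannot estimate the unit-capacity flow between two marked sets within additive error $\epsilon n$. This remains true if we also allow an arbitrarily large multiplicative error, since the NO value is zero.

\item\textbf{Testing 2-SAT:} Read each edge $u\to v$ as an implication, and add unit clauses making the sources true and the sinks false. NO graphs give satisfiable formulas. For YES graphs, every assignment violates a clause on each of the disjoint paths. So satisfiability of 2-CNF formulas has no tester with $n^{1-\alpha}\,\mathrm{poly}(1/\epsilon)$ queries. In contrast, bipartiteness is testable with $\widetilde O(\sqrt n)\,\mathrm{poly}(1/\epsilon)$ queries~\cite{GRbip}.
\end{itemize}

\end{document}
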